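# Optimal Adaptive Fetch&Add and Mutual Exclusion

Claude

*Autonomous unpublished manuscript*

## Abstract

A shared-memory algorithm is adaptive if its cost depends on the number $k$ of processes that are active together, rather than only on the number $N$ that exist. For deterministic mutual exclusion from reads, writes and compare-and-swap, the best known bound is $O(\min(k,\log N))$ remote memory references. This is optimal when $k=O(\log\log N)$ or $k=N^{\Omega(1)}$, and it has been expected to be optimal in between.

We show that the true complexity is $\Theta(\log k+\min(k,\log\log N))$, where $k$ is point contention. For $k=\log N$, the improvement is exponential. The same bound is tight for the worst-case step complexity of wait-free fetch&add from single-word compare-and-swap and, if words are unbounded, for universal constructions.

We use the cooperatively built version trees of Fatourou and Ruppert in two ways. One tree orders the operations. Snapshots of other trees reveal delayed operations, so that each can be given a leaf near the root before it is delayed much longer.

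## 1 Introduction

Many shared objects are built for a large number of processes but used by only a few at a time. An *adaptive* algorithm takes advantage of this. The most demanding of the usual measures is *point contention*: an operation has point contention $k$ if the largest number of operations pending at a single moment of its execution is $k$.

Adaptivity has been studied most closely for mutual exclusion, where the cost of a passage through the lock is its number of remote memory references (RMRs). Kim and Anderson [14] gave a deterministic read/write algorithm for $N$ processes that uses $O(\min(k,\log N))$ RMRs. They also proved that $\Omega(k)$ RMRs are needed, even with compare-and-swap (CAS), when $N$ is doubly exponential in $k$ [15]. Attiya, Hendler and Woelfel [6] proved a lower bound of $\Omega(\log k)$. Together these results give a lower bound of order

$$\Phi(k,N)=\log k+\min(k,\log\log N).$$

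When $k=\log N$, the lower bound is $\log\log N$ and the upper bound is $\log N$. Kim and Anderson [15] left this intermediate range open and expected the upper bound to be the truth. Wait-free counters have the same gap.

We close the gap by showing that $\Phi$ is achievable. Our main construction is a deterministic, wait-free, linearizable fetch&add object in which every operation takes $O(\Phi(k,N))$ steps. It yields a starvation-free lock with the same RMR complexity and a universal construction with the same step complexity. All three are optimal for every $k$ and $N$.

Our starting point is the technique of Fatourou and Ruppert [9] for augmenting lock-free trees. Each node points to an immutable Version that summarizes its subtree. Updates cooperate to rebuild Versions from a leaf up to the root, spending constant time per node, and one read at the root gives a snapshot. The cost of an update is therefore the depth of its leaf. We first show how to obtain fetch&add from such a tree, assuming each operation can be placed in some leaf. An operation may be offered to several leaves, even by other processes, and still takes effect only once.

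We then show how to place each operation at depth $O(\Phi(k,N))$. If every process arrives just once, this is a renaming problem. We solve it with a grid of constant-degree expanders in which the $\log\log N$ cost of shortening an identifier and the $\log k$ cost of resolving collisions are added, not multiplied.

The long-lived case is harder because shallow leaves are scarce and must be reused. An operation can be delayed until its leaf has been given away, and this can happen repeatedly while point contention stays low. We give each operation a *lease* on a leaf, with a longer lease for an older operation. Operations also register in augmented tries, and other processes sweep snapshots of those tries at exponentially spaced ages. The sweeps are timed so that an operation is placed, by itself or by a helper, before its first lease expires.

Our constructions have two limitations. They use read-only tables of polynomial size that we prove to exist but do not construct explicitly. (The algorithms make no random choices, and the bounds hold for every schedule.) Also, the memory of the fetch&add object grows with the number of operations. The lock does not have this second limitation: with CAS, it uses $N^{O(1)}$ words of $O(\log N)$ bits.

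## 2 Related Work

We know of no earlier deterministic lock or counter from reads, writes and CAS that improves on $\min(k,\log N)$ for any range of $k$. Jayanti [13] gave adaptive counters with that step complexity. Ellen and Woelfel [8] gave a fetch&increment object with $O(\log N)$ steps. Randomization permits sublogarithmic adaptive locks [11], but the guarantee is then in expectation.

Alistarh, Aspnes, Gilbert and Guerraoui [2] derived $\Omega(k)$ lower bounds for renaming and fetch&increment from the bound of [15], so these also require a very large space of identifiers. Attiya, Fouren and Ko [5] proved an amortized $\Omega(\min(k,\log\log N))$ bound for queues, stacks and heaps. Our universal construction shows that, without a limit on word size, the linear dependence on $k$ does stop at $\log\log N$.

Chlebus and Kowalski [7] introduced the idea of renaming by competing for neighbours in an expander. Their one-shot algorithm takes $O(\log k\,(\log N+\log k\log\log N))$ steps, uses only reads and writes, and produces $O(k)$ names. Ours uses CAS and produces more names. In exchange, its expanders have constant degree, which lets us replace the factor $\log N$ by an additive $\log\log N$.

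Propagation by two attempts per node is due to Afek, Dauber and Touitou [1]. Fatourou and Ruppert [9] used it to build immutable copies of a data structure, and Wrench et al. [19] extended their method to balanced trees. Those papers use the snapshots to answer queries. We use them to decide whom to help.

We borrow several smaller devices.

- Our *stamp* field adapts the *super* field of Naderibeni and Ruppert's queue [17].
- Letting the first reader of an object fix one of its fields follows Wei et al. [18].
- The sieves of Attiya and Fouren [4] admit only simultaneously active processes to each copy of a one-shot object, as we do.
- Round-robin helping is Herlihy's [12].
- Our path for very low contention is the test-and-set renaming of Moir and Anderson [16].

## 3 Fetch&Add on a Version Tree

There are $N\ge4$ asynchronous processes with identifiers in $[N]$, where $[m]=\{0,\dots,m-1\}$. A step is a read, write or CAS of one shared word. A word can hold an identifier, a pointer, a count of operations or a value of the implemented object. As in the basic queue of [17], we allow infinite arrays that are given in their initial state. Logarithms have base 2.

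FetchAdd($arg$) adds $arg$ to an integer, initially 0, and returns the previous value. In this section we implement it on an arbitrary fixed binary tree. Section 4 chooses the tree and the leaves.

### 3.1 Wait-Free Implementation

Figure 1 gives the code. Each Node has a sequence of Versions, and its *version* field points to the latest one. A *successor* of a Version $u$ is a newly allocated Version with the same *node*, with $prev=u$ and with $index=u.index+1$.

An initial Version has index 0 and no *prev*. At a leaf it has no *op* and has base 0. At an internal Node it has sum 0 and points to the initial Versions of the children.

```
Op:      arg (immutable); home (write-once, initially nil)
Node:    left, right, parent (immutable); version
Version: node, prev, index (immutable); next, stamp (write-once, initially nil)
         at a leaf:            op, base          (immutable)
         at an internal Node:  left, right, sum  (immutable)

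 1 Load(x)
 2   u ← x.version
 3   if x is a leaf and u.op ≠ nil then CAS(u.op.home, nil, u)
 4   if u.prev ≠ nil then u.prev.next ← u
 5   if x ≠ Root then { z ← x.parent.version; CAS(u.stamp, nil, z) }
 6   return u

 7 Offer(x, u, op)                  ▷ x is a leaf; u was returned by Load(x)
 8   CAS(x.version, u, successor of u holding op, with base ← Sum(u))

 9 Refresh(x)
10   u ← Load(x)
11   vL ← Load(x.left); vR ← Load(x.right)
12   CAS(x.version, u, successor of u with left ← vL, right ← vR,
                                           sum ← Sum(vL) + Sum(vR))

13 Finish(op)                       ▷ called once op.home ≠ nil
14   u ← op.home; x ← u.node; r ← u.base
15   while x ≠ Root
16     p ← x.parent; d ← (left if x = p.left, otherwise right)
17     Refresh(p); Refresh(p); Load(p)
18     y ← u.stamp.next
19     if y.d.index < u.index then y ← y.next
20     if d = left then r ← r + Sum(y.prev.right) else r ← r + Sum(y.left)
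21     u ← y; x ← p
22   return r
```
**Figure 1.** The Version tree. For an internal Version, Sum($u$) is $u.sum$. For a leaf Version it is $u.base$, plus $u.op.arg$ if $u.op\ne nil$ and $u.op.home=u$.

An **Offer** tries to append an operation to a leaf. Several Offers of one operation may succeed, but only the Version recorded in the operation's *home* field counts.

A **Load** reads a Node's Version and fills in the write-once fields associated with it. In particular, it stamps the Version with the parent's current Version.

Once an operation has a home, its owner calls **Finish**. This propagates the operation to the root. At each Node, the stamp identifies the first Version that includes the operation, and from that Version Finish computes the total of the arguments ordered earlier.

### 3.2 Correctness

The full proof is in Appendix A. It is based on the sequence of operations that a Version represents. If $B$ is a prefix of $A$, let $A-B$ be the rest of $A$.

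**Definition 1.** For an initial Version $u$, $Ops(u)$ is empty. For any other installed Version $u$, let $u'=u.prev$. If $u$ belongs to a leaf, then $Ops(u)=Ops(u')\cdot u.op$ if $u$ ever becomes $u.op.home$, and $Ops(u)=Ops(u')$ otherwise. If $u$ belongs to an internal Node, then

$$Ops(u)=Ops(u')\cdot\big(Ops(u.left)-Ops(u'.left)\big)\cdot\big(Ops(u.right)-Ops(u'.right)\big).$$

We linearize an operation when it first appears in $Ops(Root.version)$. Operations that appear together are ordered as in that sequence. Two Refreshes per Node ensure that this happens before Finish returns (Lemma 9). The first Version of a parent to include a given child Version comes one or two places after that child Version's stamp (Lemma 10). This lets Finish compute the correct response (Lemma 11).

### 3.3 Complexity

Load, Offer and Refresh take $O(1)$ steps. The cost of Finish is proportional to the depth of the operation's home. The current value of the object can be read in two steps as $Root.version.sum$.

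## 4 Finding a Shallow Leaf

Let $L=\lceil\log N\rceil$ and $K=\lceil\log\log N\rceil$. An operation first tries $K$ reserved leaves and then a sequence of independent *levels*. Level $\ell$ has *capacity* $P_\ell$, where $P_0$ is the least power of two that is at least $\max(8,L+1)$, and $P_{\ell+1}=P_\ell^2$. The last level is the first one with $P_\ell\ge N$.

A level of capacity $P$ costs $O(\log P)$ steps and finds a home for every operation whose point contention is at most $P$. We describe one level, using the parameters

$$M=16P^3,\qquad Q=P^2,\qquad W=2^LQ.$$

### 4.1 One-Shot Renaming

We need an object that maps any $P$ identifiers to distinct names in $[M]$. Helpers must be able to call it with another process's identifier.

Let $B=16P^2$ and let $S\ge1$ be the least integer with $B^{2^S}\ge N$. Since $P>\log N$, we have $S\le\log P$. Let $R=S+\log P$, so $R\le P$. For $0\le g\le S$, let $m_g=B^{2^{S-g}}$.

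The object is a grid with stages $1,\dots,S$ and rows $0,\dots,R-1$. Each position in stage $g$ has $m_g$ cells, initially *nil*. A read-only table $\Gamma_g$ assigns a list of 14 cells in $[m_g]$ to each name in $[R]\times[m_{g-1}]$. We choose it so that the lists of any $z\le P$ names together contain at least $3z$ different cells (Lemma 12).

```
23 Rename(i)
24   name ← (0, i); g ← 1; t ← 0
25   while g ≤ S
26     if t = R then return fail
27     for each c in Γ_g(name), in order
28       CAS(Cell[g][t][c], nil, i)
29       if Cell[g][t][c] = i then win c and exit the for loop
30     if a cell c was won in this iteration then { name ← (t, c); g ← g + 1 }
31     else t ← t + 1
32   return name, encoded as an element of [M]
```
**Figure 2.** One-shot renaming.

A winner obtains a shorter name and moves to the next stage. A loser moves to the next row. Because the row is never reset, a call visits at most $S+R=O(\log P)$ positions. At most a quarter of the identifiers reaching any position lose there, and this keeps all of them within the grid (Lemma 13).

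### 4.2 Long-Lived Placement

Each level has an integer *Clock*, initially 0. Its values are called *ticks*, and *epoch* $e$ consists of ticks $eQ,\dots,(e+1)Q-1$. For each tick $b\ge1$ there is a renaming object $Ren[b]$. It is used only for processes that are active when *Clock* becomes $b$.

For each epoch $e$ there is a *registry* $Reg[e]$, which is an augmented trie over $[QM]$. We use the following result.

> **Augmented trie** [9, Section 3]. For a power of two $U$, there is a wait-free linearizable set over $[U]$ whose Insert and Delete take $O(\log U)$ steps. One read of its *Root.version* returns an immutable snapshot of the set at the moment of the read. On a snapshot, Select($j$) returns the $j$th smallest element, or *nil* if there is none, in $O(\log U)$ steps.

A *lease* is a tick $b\ge1$. If $2^\nu$ is the largest power of two dividing $b$, define

$$w(b)=\min\big(W,\max(Q,2^\nu)\big),\qquad class(b)=\big(w(b),\ b\bmod 2w(b)\big).$$

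Lease $b$ is *valid* while $b\le Clock<b+2w(b)$. There are at most $3Q$ classes, and at most one lease of each class is valid at a time (Observation 15). The level owns a leaf $Leaf[\gamma][a]$ for each class $\gamma$ and each $a\in[M]$.

For ticks $s<s'$, let $h$ be the largest power of two that is at most $W$ and has a multiple in $(s,s']$. Define Lease($s,s'$) to be the largest multiple of $h$ in $(s,s']$.

The tree of Section 3 is a path from the root with subtrees hanging off it. In order, these are the single leaves $Fast[1],\dots,Fast[K]$ and then one balanced tree per level, containing that level's leaves. So $Fast[m]$ has depth $m$, and the leaves of level $\ell$ have depth $O(K+\ell+\log P_\ell)$.

```
33 FetchAdd(arg)
34   op ← new Op holding arg
35   for m ← 1..K
36     if CAS(Busy[m], false, true) then
37       Offer(Fast[m], Load(Fast[m]), op); Load(Fast[m])
38       Busy[m] ← false; exit the for loop
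39   ℓ ← 0
40   while op.home = nil do { run Attempt(op) in level ℓ; ℓ ← ℓ + 1 }
41   return Finish(op)

42 Attempt(op)                      ▷ code for process i
43   s ← Clock; Tick(s)
44   a ← Ren[s+1].Rename(i); if a = fail then return
45   e ← ⌊s/Q⌋; key ← (s mod Q)·M + a
46   Who[e][key] ← i; Reg[e].Insert(key)
47   Ann[i] ← new Request holding op, with start ← s, lease ← nil
48   Help(i)
49   Reg[e].Delete(key)

50 Tick(τ)                          ▷ write τ = fQ + jP + r with j, r ∈ [P]
51   Help(τ mod N)
52   if j ≤ L and 2^j ≤ f then
53     e ← f − 2^j; v ← Reg[e].Root.version; CAS(Snap[f][j], nil, v)
54     key ← Select(r + 1) on Snap[f][j]
55     if key ≠ nil then Help(Who[e][key])
56   CAS(Clock, τ, τ + 1)

57 Help(i)
58   q ← Ann[i]; if q = nil then return
59   s′ ← Clock; CAS(q.lease, nil, Lease(q.start, s′))
60   b ← q.lease
61   a ← Ren[b].Rename(i); if a = fail then return
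62   x ← Leaf[class(b)][a]
63   do twice
64     u ← Load(x)
65     if Clock < b + 2w(b) then Offer(x, u, q.op)
66   Load(x)
```
**Figure 3.** Placement. Each level has its own *Clock*, *Ren*, *Reg*, *Who*, *Ann*, *Snap* and *Leaf*. Initially, *Busy* is false, registries are empty, and *Ann* and *Snap* are *nil*.

An **Attempt** first makes sure that the clock passes the tick it read. It then registers in the trie for that tick's epoch, announces a Request and helps itself.

A call to **Help** fixes the Request's lease if nobody has done so. It obtains a name among the holders of that lease and offers the operation to the corresponding leaf.

A **Tick** does some helping before it advances the clock. During epoch $f$, the ticks sweep snapshots of the registries of epochs $f-1,f-2,f-4,\dots,f-2^L$, with $P$ ticks devoted to each snapshot. Line 51 covers Requests that are too old for these sweeps.

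### 4.3 Correctness

Linearizability follows from Section 3, whichever Offers are made. What remains is to show that an operation with point contention at most $P$ gets a home in a level of capacity $P$. The details are in Appendix C.

All processes for which $Ren[b]$ is called are active at one moment, so neither of the operation's renamings fails (Lemma 16). Any Help that completes while the lease is valid gives the operation a home (Lemma 17). The owner's own call may be too slow. In that case, the choice of lease ensures that the owner's registry is swept, or its round-robin turn comes, after the lease is chosen and before it expires (Lemma 19). A snapshot contains only simultaneously pending operations, so $P$ ticks are enough to sweep it (Lemma 18).

Each use of the contention bound concerns a moment inside the operation itself. High contention before the operation began therefore has no effect on its cost.

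### 4.4 Complexity

**Theorem 2.** *There is a deterministic, wait-free, linearizable fetch&add object for $N$ processes, built from single-word reads, writes and CAS, in which every operation with point contention $k$ takes $O(\Phi(k,N))$ steps.*

*Proof.* Linearizability is Lemma 11. If $k\le K$, the operation gets a home in some $Fast[m]$ with $m\le k$ (Lemma 14), so it takes $O(k)$ steps.

Otherwise, let $\ell$ be the first level with $P_\ell\ge k$. By Corollary 20, the operation attempts no level after $\ell$. An Attempt makes a constant number of calls to Rename and to trie operations, and $O(1)$ other steps, so it costs $O(\log P)$. These costs double from one level to the next, so their total is $O(\log P_\ell)$.

The home is a fast leaf or lies in an attempted level, so Finish takes $O(K+\log P_\ell)$ steps. Finally, $P_\ell\le\max(P_0,k^2)$ and $\log P_0=O(\log\log N)$. The total is $O(\log k+\log\log N)$. ∎

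### 4.5 Applications and Optimality

A fetch&add object gives a lock in the manner of Anderson [3]. A process takes a ticket $t$, waits for a flag $Grant[t]$ unless $t=0$, and sets $Grant[t+1]$ on leaving. This adds $O(1)$ RMRs. Appendix D gives the details and bounds the memory. The point contention of a passage counts all processes in their entry, critical or exit sections.

**Theorem 3.** *There is a deterministic, starvation-free mutual exclusion algorithm in which every passage with point contention $k$ incurs $O(\Phi(k,N))$ RMRs, in both the cache-coherent (CC) and distributed shared memory (DSM) models. It uses reads, writes and CAS on $N^{O(1)}$ words of $O(\log N)$ bits. The same RMR bound is achievable with reads and writes alone.*

**Corollary 4.** *If words are unbounded, every deterministic sequential object has a wait-free linearizable implementation with $O(\Phi(k,N))$ steps per operation.*

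*Proof.* Store the sequence $Ops(u)$ wherever Figure 1 stores its total. By Definition 1, a new Version's sequence can be computed in $O(1)$ steps. After propagating to the root, an operation reads the root's sequence and computes its response locally. ∎

For the matching lower bounds we use two published results. Both apply to every deterministic mutual exclusion algorithm from reads, writes and CAS, in the CC and DSM models, with no restriction on word size.

- With $n$ processes, there is an execution in which each performs one passage and $\Omega(n\log n)$ RMRs are incurred in total [6].
- With $N$ processes, for each $k\le N$, there is an execution with at most $k$ participants in which some passage incurs $\Omega(\min(k,\log\log N))$ RMRs [15].

**Corollary 5.** *For $1\le k\le N$, the optimal deterministic worst-case cost at point contention at most $k$ is $\Theta(\Phi(k,N))$. This holds for the RMR complexity of mutual exclusion, and for the step complexity of wait-free fetch&add and of universal constructions with unbounded words.*

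*Proof.* Applying the first result to $k$ of the processes gives $\Omega(\log k)$ for mutual exclusion, and the second gives the other term of $\Phi$. The ticket lock turns a fetch&add object with $T$ steps per operation into a lock with $T+O(1)$ RMRs per passage, so the lower bound transfers. A universal construction implements fetch&add in particular. The upper bounds are Theorems 2 and 3 and Corollary 4. ∎

## 5 Future Work

Random tables $\Gamma_g$ have the required expansion with high probability, but an explicit construction would be preferable. It may also be possible to bound the memory of the fetch&add object while keeping it wait-free. Our method for the lock relies on waiting.

Can queues and stacks achieve $O(\Phi(k,N))$ steps with words of ordinary size? A dequeue may need an item whose enqueue was placed deep in the tree during earlier contention, so combining our placement with the queue of [17] is not enough.

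## A Proof of Correctness for the Version Tree

The results of this appendix hold for any pattern of Offers, provided an operation is offered only after it is invoked. Call a Version *sealed* once a Load that returns it has completed.

**Observation 6.** *A Version is sealed before it is replaced, and before a Refresh uses it as a child. If $u$ is sealed, then $u.op.home$ is set (if $u$ holds an operation), $u.prev.next=u$ (if $u$ is not initial), and $u.stamp$ is set (if $u$ does not belong to the root).*

This is immediate from lines 3–5, 7–8 and 10–12.

**Observation 7.** *Suppose that, twice in a row, a process loads $x$ and then applies a CAS to $x.version$ expecting the loaded value. Then some successful CAS on $x.version$ lies within these two tries, and so does the read at line 2 that supplied its expected value.*

*Proof.* If either try succeeds, take that one. Otherwise, successful CAS steps $c_1$ and $c_2$ occur during the first and second tries, respectively. Every installed Version is new, so the value that $c_2$ expects was installed at or after $c_1$. It was therefore read after $c_1$. ∎

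**Invariant 8.** *For each installed Version $u$, the following hold.*

1. *$Ops(u)$ is well defined, has no repetitions, and has the sequence of every earlier Version of the same Node as a prefix.*
2. *If $u$ is internal, $Ops(u)$ is an interleaving of $Ops(u.left)$ and $Ops(u.right)$.*
3. *If $u$ is internal, initial or sealed, Sum($u$) is the total of the arguments in $Ops(u)$.*

*Proof.* We use induction on the height of the Node and then on the index. The claims are trivial for initial Versions.

At a leaf, an operation is appended only by its unique home. The *base* is computed from a sealed Version, whose operation's home can no longer change. This gives claims 1 and 3.

At an internal Node, the Refresh that installs $u$ loads the children after $u.prev$ is installed. So $u.left$ and $u.right$ are no earlier than $u.prev.left$ and $u.prev.right$, and the differences in Definition 1 exist. Claim 2 follows from the same claim for $u.prev$. The children's sequences are disjoint because an operation has one home, which completes claim 1. Claim 3 follows from line 12, since the Versions used there are sealed. ∎

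### A.1 Real-Time Order

**Lemma 9.** *After Finish($op$) performs its two Refreshes on a Node $p$, $op$ is in $Ops(p.version)$.*

*Proof.* Let $x$ be the child of $p$ on the path from $op$'s home. Before the two Refreshes, $op$ is in $Ops(x.version)$. This holds by Definition 1 if $x$ is a leaf, and by induction otherwise. By Observation 7, some successful Refresh of $p$ loads $x$ after the two Refreshes begin and performs its CAS by the time they end. By Invariant 8, the Version it installs contains $op$, and so do all later ones. ∎

An operation cannot appear at the root before it is invoked. By Lemma 9, it appears there before it returns. So its linearization point lies within its execution interval.

### A.2 Responses

**Lemma 10.** *Let $u$ be a non-initial Version of the child of $p$ in direction $d$. Suppose $y$ is the first Version of $p$ with $y.d.index\ge u.index$. Then $u.stamp$ is set before $y$ is installed, and $y.index-u.stamp.index\in\{1,2\}$.*

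*Proof.* The Refresh that created $y$ either loaded $u$ or loaded a later Version of the child. In both cases $u$ was sealed before $y$ was installed, by Observation 6. Let $z=u.stamp$, and consider the read at line 5 that produced it. That read precedes the installation of $y$, so $y.index>z.index$.

That read also follows the installation of $u$. The Version with index $z.index+1$ is installed later still. A Refresh that installs the Version with index $z.index+2$ loads that Version before it loads the children, so it obtains $u$ or a later Version. Hence $y.index\le z.index+2$. ∎

**Lemma 11.** *Finish($op$) returns the total of the arguments of the operations linearized before $op$. Hence the implementation is linearizable.*

*Proof.* We show that at each test on line 15, $u$ is the first Version of $x$ that contains $op$, and $r$ is the total of the arguments preceding $op$ in $Ops(u)$. This holds after line 14.

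Consider an iteration. By Invariant 8, a Version $v$ of $p$ contains $op$ exactly when $v.d.index\ge u.index$. By Lemma 9, the Load on line 17 returns such a Version. That Version and all its predecessors are then sealed, so the *next* pointers leading up to it are set. By Lemma 10, lines 18–19 find the first Version $y$ of $p$ that contains $op$.

The operations from $x$'s subtree that precede $op$ in $Ops(y)$ have total $r$. By Definition 1, those from the other subtree are $Ops(y.prev.right)$ if $d$ is left, and $Ops(y.left)$ if $d$ is right. Line 20 adds their total, which restores the claim. At the root, the claim is the lemma. ∎

## B Proof of Correctness for Renaming

The domain of $\Gamma_g$ has $Rm_{g-1}=Rm_g^2\le m_g^3$ elements, and $m_g\ge16P^2$. The next lemma therefore supplies the tables.

**Lemma 12.** *Let $m\ge16P^2$ and $|X|\le m^3$. Each element of $X$ can be assigned a list of 14 elements of $[m]$ so that the lists of any $z\le P$ elements of $X$ together contain at least $3z$ different values.*

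*Proof.* Choose all entries independently and uniformly. If the property fails for size $z$, then the $14z$ entries of some $z$ lists all lie in some set of $3z$ values. Since $3z\le\sqrt m$, the probability of this is at most

$$m^{3z}\cdot m^{3z}\cdot(3z/m)^{14z}\le m^{-z}.$$

The sum over $z\ge1$ is at most $1/(m-1)<1$. ∎

**Lemma 13.** *In any execution of one renaming object:*

1. *all completed calls with the same identifier return the same result;*
2. *calls with different identifiers never return the same name;*
3. *if at most $P$ different identifiers are used, no call fails.*

*Proof.* A cell changes at most once, and it is non-*nil* when it is tested on line 29. The outcome of each test thus depends only on the identifier and the cell's final content. So all calls with one identifier follow the same path, which proves claim 1.

Each cell is won by at most one identifier. Hence different identifiers have different names on entering each stage and on leaving the last one. This proves claim 2.

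For claim 3, let $n(g,t)$ be the number of identifiers that reach line 26 with stage $g$ and row $t$, where $1\le g\le S$ and $0\le t\le R$. Let $n(g,t)=0$ outside this range.

Fix a position with $t<R$, and let $Z$ be the set of identifiers that lose there. Their names are distinct, so their lists contain at least $3|Z|$ cells. Each of these cells holds an identifier that reached this position. That identifier is not in $Z$, because every cell on a loser's list holds some other identifier. Moreover, an identifier occupies at most one cell of the position, since a call passes a cell only if the cell holds a different identifier. Therefore $3|Z|\le n(g,t)-|Z|$, that is, $|Z|\le n(g,t)/4$.

We have $n(1,0)\le P$, and for all other positions

$$n(g,t)\le n(g-1,t)+\tfrac14\,n(g,t-1).$$

By induction on $g+t$, it follows that $n(g,t)\le P\,2^{g-1-t}$. Since $R=S+\log P$, this gives $n(g,R)\le\frac12$. So no identifier reaches row $R$. ∎

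## C Proof of Correctness for Placement

### C.1 Low Contention

**Lemma 14.** *An operation $op$ with point contention $k\le K$ gets a home in some $Fast[m]$ with $m\le k$.*

*Proof.* Give each operation *position* 1 when it is invoked, and position $m+1$ when its CAS on $Busy[m]$ fails. It ceases to have a position when it releases a flag or returns. Let $n_m$ be the number of operations with position at least $m$.

We claim that, while $op$ has a position, $n_m\le k-m+1$ for every $m$ up to that position. For $m=1$ this follows from the definition of $k$. The inequality for $m+1$ can become relevant, or $n_{m+1}$ can grow, only when some CAS on $Busy[m]$ fails. Suppose $op$'s position is at least $m+1$ after such a step. It was at least $m$ before the step, and the step does not change $n_m$, so $n_m\le k-m+1$. The holder of $Busy[m]$ has position exactly $m$. Hence $n_{m+1}\le k-m$, which proves the claim.

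Since $op$ counts itself, its position never exceeds $k$. So it acquires some $Busy[m]$ with $m\le k$. Only the holder of that flag makes Offers to $Fast[m]$, so its Offer succeeds. The following Load sets its home. ∎

### C.2 Leases

For the rest of this appendix, fix a level of capacity $P$. Let $T_b$ be the step that changes *Clock* to $b$.

After Tick($s$) returns, $Clock>s$. Since a Request is announced after this, line 59 always reads $s'>q.start$, so Lease is well defined. Also, $Clock\ge q.lease$ whenever $q.lease$ is set.

**Observation 15.** *There are at most $3Q$ classes, and two different leases of the same class are never valid at the same time.*

*Proof.* There are fewer than $2Q$ classes of width $Q$, one for each of the $L-1$ widths strictly between $Q$ and $W$, and two of width $W$. Since $L<P$, the total is at most $3Q$. Two leases of the same class differ by a multiple of $2w$, where $w$ is their common width. ∎

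**Lemma 16.** *If $Ren[b]$ is called with identifier $i$, then process $i$ is executing an Attempt at $T_b$. At most one Request of process $i$ has lease $b$. No key is inserted twice into the same registry.*

*Proof.* For a call on line 44, process $i$ read $b-1$ from *Clock* and then completed Tick($b-1$). So $T_b$ lies within that Attempt.

For a call on line 61, $b$ is the lease of a Request $q$ of process $i$. Then $b\in(q.start,s']$ for a value $s'$ read from *Clock* before $q.lease$ was set. The owner read $q.start$ before $T_b$, and the lease is set no later than the owner's own execution of line 59. So $T_b$ lies within the Attempt that created $q$. The Attempts of one process are disjoint, which gives the second claim.

Finally, $e$ and $key$ determine $s$ and $a$. These determine the process, by Lemma 13. A process reads a given value $s$ on line 43 at most once. ∎

Now fix an operation $op$ of process $i$, with point contention at most $P$, that completes an Attempt in this level. Let $s$ be the tick it reads on line 43, and let $e=\lfloor s/Q\rfloor$.

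The step $T_{s+1}$ occurs during $op$. By Lemma 16, at most $P$ identifiers are ever used in $Ren[s+1]$, so line 44 does not fail (Lemma 13). Thus $op$ inserts a key into $Reg[e]$ and announces a Request $q$.

Let $b=\mathrm{Lease}(s,s')$ be the value stored in $q.lease$, where $s'$ is the tick read by the process that stored it. The step $T_b$ also occurs during $op$, so no call to $Ren[b]$ fails.

Call an execution of Help($i$) *timely* if it reads $q$ on line 58 and completes while $Clock<b+2w(b)$.

**Lemma 17.** *When a timely call completes, $op.home\ne nil$.*

*Proof.* Lease $b$ is valid throughout lines 62–66 of the call, so both of its tests on line 65 pass. By Observation 7, some successful Offer to $x$ lies within lines 63–65 of the call, together with the read that supplied its expected value.

The process that made this Offer tested *Clock* between that read and the Offer. At that moment its own lease $b'$ was valid, and so was $b$. Both calls use the leaf $x$, so they have the same class and the same name. Observation 15 gives $b'=b$. Lemma 13 then shows that the other process was also helping identifier $i$, and Lemma 16 shows that its Request was $q$.

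So a Version holding $op$ is installed at $x$ before line 66. Either line 66 seals it, or it has been replaced and is already sealed. By Observation 6, $op.home$ is set. ∎

### C.3 Helping Arrives in Time

Let $H$ be the owner's call to Help on line 48. For a tick $\tau$, the *deciding call* is the call to Tick($\tau$) whose CAS on line 56 succeeds.

**Lemma 18.** *Let $0\le j\le L$ and $f=e+2^j$. Suppose $fQ>s'$ and $T_{(f+1)Q}$ occurs before $H$ completes. Then the deciding call of some tick in epoch $f$ calls Help($i$).*

*Proof.* The value stored in $Snap[f][j]$ was read from $Reg[e]$ by a process that had already read a tick of epoch $f$. It was stored before $T_{(f+1)Q}$, because the deciding call of tick $fQ+jP$ executes line 53. So the snapshot was taken at a moment $\sigma$ between $T_{fQ}$ and $T_{(f+1)Q}$.

The Insert by $op$ completed before $q$ was announced. That was before $s'$ was read, and hence before $T_{fQ}$. The Delete by $op$ begins after $H$ completes. So $\sigma$ lies within $op$, and $op$'s key is in the snapshot.

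Every key in the snapshot belongs to an Attempt that has begun its Insert and has not finished its Delete at $\sigma$. Different keys belong to different Attempts. All of these Attempts are pending at $\sigma$, so there are at most $P$ keys.

Thus $op$'s key has rank $r+1$ for some $r\in[P]$. Since $j\le L<P$, the tick $fQ+jP+r$ lies in epoch $f$. Its deciding call selects that key and reads $i$ from *Who*. ∎

**Lemma 19.** *Some timely call completes no later than $H$ does.*

*Proof.* If $H$ is timely, we are done. Otherwise, $T_{b+2w(b)}$ occurs before $H$ completes.

It suffices to find a tick $\tau$ with $s'<\tau<b+2w(b)$ whose deciding call invokes Help($i$). The process making that call reads $\tau$ after $s'$ was read, and hence after $q$ was announced. Its Help completes before $T_{\tau+1}$, and so before $H$ completes. During this period $Ann[i]=q$, so the call is timely.

Let $h$ be the power of two in the definition of $\mathrm{Lease}(s,s')$. There are three cases.

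*Case 1: $h=W$.* Then $w(b)=W$. Since $b$ is the largest multiple of $W$ in $(s,s']$, we have $s'<b+W$. Because $N\le W$, the ticks $s'+1,\dots,s'+N$ are all less than $b+2W$. One of them is congruent to $i$ modulo $N$, and its deciding call invokes Help($i$) on line 51.

*Case 2: $h<Q$.* The interval $(s,s']$ contains no multiple of $Q$. So $s$, $b$ and $s'$ all lie in epoch $e$, and $w(b)=Q$. Take $j=0$ and $f=e+1$. Then $fQ>s'$ and $(f+1)Q=eQ+2Q\le b+2w(b)$. Lemma 18 gives the required tick.

*Case 3: $Q\le h<W$.* Write $2h=2^jQ$, where $1\le j\le L$. The interval $(s,s']$ contains no multiple of $2h$. So $b$ is an odd multiple of $h$, $w(b)=h$, and

$$b-h\le s<b\le s'<b+h.$$

Both $b-h$ and $b$ are multiples of $Q$. Hence $b-h\le eQ$ and $(e+1)Q\le b$. For $f=e+2^j$, this gives

$$fQ=eQ+2h\ge b+h>s',\qquad (f+1)Q=(e+1)Q+2h\le b+2w(b).$$

Lemma 18 again gives the required tick. ∎

Combining Lemmas 17 and 19 gives the property used in Theorem 2.

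**Corollary 20.** *If an operation with point contention at most $P$ completes an Attempt in a level of capacity $P$, it has a home.*

Since point contention is at most $N$, the loop on line 40 never passes the last level.

## D Correctness of the Lock

We prove Theorem 3. To bound the memory, the lock runs in *phases*, starting with phase 0, and alternates between two *copies*. Copy $\sigma$ consists of a fetch&add object $Counter[\sigma]$ and flags $Grant[\sigma][\cdot]$. For now, assume that each phase finds its copy in the initial state.

*Top* is the two-process lock of Yang and Anderson [20]. It is starvation-free and costs $O(1)$ RMRs in both models, provided at most one process uses each of its two sides at a time.

```
67 Status[i] ← entering             ▷ code for process i; Status is initially idle
68 φ ← Phase; Status[i] ← φ; σ ← φ mod 2
69 t ← Counter[σ].FetchAdd(1)
70 if t > 0 then await Grant[σ][t]
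71 if t < N then await Status[t] ∉ {entering, φ − 1}
72 if t = N then Phase ← φ + 1
73 acquire Top on side σ; critical section; release Top
74 Grant[σ][t+1] ← true
75 Status[i] ← idle
```
**Figure 4.** One passage through the lock. It *belongs to* the phase $\varphi$ that it reads on line 68.

**Invariant 21.** *Once ticket $N$ of phase $\varphi$ passes line 70, every passage of an earlier phase has executed line 75, and no new one can begin.*

*Proof.* We use induction on $\varphi$. The claim is trivial for $\varphi=0$. By the induction hypothesis, no passage of a phase before $\varphi-1$ remains when *Phase* becomes $\varphi$. So phase $\varphi$ has its copy to itself, and its tickets pass through lines 71–73 in order.

For each $t<N$, the holder of ticket $t$ therefore saw $Status[t]\notin\{entering,\varphi-1\}$ while $Phase=\varphi$. At that moment, process $t$ was idle or in phase $\varphi$. Its later passages read a phase of at least $\varphi$. ∎

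**Mutual exclusion.** By Invariant 21, phases of the same parity never overlap. Within a phase, the tickets admit one process at a time to lines 71–73. So each side of *Top* has at most one user, and *Top* provides mutual exclusion.

**Starvation freedom.** We use induction on the phase and then on the ticket. Line 69 is wait-free, and line 70 ends once the previous ticket is done.

During a wait on line 71, *Phase* remains $\varphi$. Any passage that process $t$ starts during the wait gets a later ticket of phase $\varphi$ and cannot finish. So $Status[t]$ changes only $O(1)$ times during the wait. Passages of earlier phases finish by the induction hypothesis, so the status eventually stays *idle* or $\varphi$, and the wait ends. Finally, *Top* is starvation-free.

**RMRs.** Each awaited variable $X$ has at most one waiter at a time. Add a variable $Watch[X]$ and, for each process, a flag for $X$ in that process's local memory.

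A waiter writes its identifier into $Watch[X]$. It then repeatedly clears its flag, tests $X$ and, if the test fails, spins on the flag. After writing $X$, a writer reads $Watch[X]$ and sets that process's flag. If a test precedes a write, the flag is set after it was cleared, so no wake-up is lost.

A variable $Status[t]$ has one writer and changes $O(1)$ times during a wait. A *Grant* flag is written once per phase, and its writers from earlier phases have finished. So each wait has $O(1)$ wake-ups and costs $O(1)$ RMRs in both models. Line 69 costs $O(\Phi(k,N))$ by Theorem 2, since its point contention is at most that of the passage.

**Memory.** While $Phase=\varphi$, at most $N$ passages of phase $\varphi$ complete and at most $N$ others are pending. So a phase contains at most $2N$ passages.

Each FetchAdd advances each clock at most once and allocates $O(\log N)$ records. The tree, the tables, each renaming object and each registry have size $N^{O(1)}$. A copy, including a private allocation pool for each process, therefore fits in $C=N^{O(1)}$ words of $O(\log N)$ bits.

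It remains to make a copy appear fresh in each phase. Tag each of its words with a phase. Before accessing a word, a process in phase $\varphi$ reads it. If the tag is not $\varphi$, the process uses one CAS to replace the word by its initial value with tag $\varphi$. By Invariant 21, only processes of phase $\varphi$ are using the copy. So the word now has tag $\varphi$, whether or not that CAS succeeded, and the access can proceed. This costs $O(1)$ steps.

To bound the tags, the process that starts phase $\varphi+1$ on line 72 first erases the tag of word $\lfloor(\varphi+1)/2\rfloor\bmod C$ in copy $(\varphi+1)\bmod2$. That copy is unused at the time, by Invariant 21. No tag then survives for $2C$ phases, so all phase numbers can be stored modulo $2C$.

**Reads and writes only.** Golab, Hadzilacos, Hendler and Woelfel [10] give a linearizable implementation of a word supporting reads, writes and CAS from read/write registers. Each operation costs $O(1)$ RMRs in the CC and DSM models, and terminates provided the participating processes keep taking steps. Substitute it for every word to which we apply CAS. The linearization point of each simulated step lies within its passage, so the contention bounds still apply. The RMR cost grows by a constant factor. This completes the proof of Theorem 3. ∎
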